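\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\W}{{\mathcal W}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\J}{{\mathcal J}}
\newcommand{\htwo}{h^0_{(2)}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\im}{im}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Adjoint series and large fundamental groups]{Sublinear bounds for adjoint series on varieties with large fundamental group}
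\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A complex projective manifold has large fundamental group if its universal cover has no compact subvarieties of positive dimension, and generically large fundamental group if these miss a very general point. Koll\'ar showed that the $m$-canonical map of an $n$-fold of general type with generically large algebraic fundamental group is birational for $m\ge 10^n$. We prove that $m\ge 16n^{2/5}$ suffices, and we only need the topological fundamental group to be generically large. When the group is large, we obtain a statement at every point: if $L$ is ample and $L-K_X$ is nef, then $K_X+mL$ is base point free and separates points for $m\ge \frac52 n^{3/4}$. For large $n$, this is far below Fujita's bound.
\end{abstract}

\maketitle

The problem behind this paper is to decide how large the weight must be before automorphic forms separate points. Let $X$ be a smooth complex projective variety of dimension $n$ with universal cover $\tilde X$. Following Koll\'ar \cite{kollar,kollar2}, we say that $X$ has {\em large fundamental group} if $\tilde X$ contains no compact analytic subset of positive dimension. The group is {\em generically large} if the images of all such subsets lie in a countable union of proper subvarieties of $X$. The following have large fundamental group:
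\begin{enumerate}
\item[(a)] compact free quotients of bounded domains,
\item[(b)] projective manifolds which are K\"ahler-hyperbolic \cite{gromov} or aspherical, and
\item[(c)] projective manifolds with a finite map to one of these.
\end{enumerate}

Koll\'ar proved that if $X$ is of general type and its {\em algebraic} fundamental group is generically large, then $|mK_X|$ is birational for $m\ge 10^n$ \cite{kollar}, \cite[chap.~16]{kollar2}. Takayama \cite{takayama} extended the underlying nonvanishing theorem to the topological fundamental group. With no assumption on the group, the optimal bound is at least doubly exponential in $n$ \cite{etw}. At the other extreme, $m=3$ works for varieties of maximal Albanese dimension \cite{jlt}. This leaves open whether the bound in Koll\'ar's theorem is really exponential. We show that it is sublinear.

\begin{thm}\label{thm:bir}
Let $X$ be a smooth projective $n$-fold of general type with generically large fundamental group. Then $|mK_X|$ defines a birational map for every integer $m\ge 16\,n^{2/5}$.
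\end{thm}

One can also ask what happens at every point. For an ample line bundle $L$ on an arbitrary projective manifold, Fujita conjectured that $K_X+mL$ is free for $m\ge n+1$. After work of Angehrn-Siu \cite{as}, Helmke \cite{helmke}, Ghidelli-Lacini \cite{gl}, Han \cite{han} and others, this was proved in \cite{oai}. Ghidelli and Lacini obtain separation of points with $m$ of order $n\log\log n$. Projective space shows that a linear bound is needed in general, even when $L-K_X$ is nef. A large fundamental group changes this.

\begin{thm}\label{thm:free}
Let $X$ be a smooth projective $n$-fold with large fundamental group, and let $L$ be an ample line bundle such that $L-K_X$ is nef. Then $|K_X+mL|$ is base point free and defines an injective morphism for every integer $m\ge \frac52\,n^{3/4}$.
\end{thm}

Taking $L=K_X$ gives the following.

\begin{cor}
Let $\Gamma$ be a group acting freely, properly discontinuously and cocompactly on a bounded domain in $\C^n$ by biholomorphisms. For $m\ge \frac52 n^{3/4}+1$, the $\Gamma$-invariant $m$-canonical forms have no common zero, and they separate the orbits of $\Gamma$.
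\end{cor}

We do not know whether either theorem holds with a bound independent of $n$, and we do not prove anything about tangent vectors.

The fundamental group enters through theorem \ref{thm:severi}, which bounds the von Neumann dimension of a space of $L^2$ sections by a volume. For an adjoint bundle this dimension is an Euler characteristic, hence an integer. It follows that adjoint bundles on $k$-dimensional subvarieties have volume at least $k!$. We apply this to a decreasing chain of log canonical centres. The centres are cut out by basis type divisors in the sense of \cite{fo}, but the bases are left unspecified until the chain is complete. They can then be chosen in different ways, to get the three inequalities of propositions \ref{prop:general} and \ref{prop:weights}. The theorems follow by comparing these. The counting argument in lemma \ref{lemma:module} is a variant of one used in \cite{oai}. Other sources are indicated as we go.

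\section{Thresholds, adjunction and $L^2$ sections}

Here we collect the known results that we use. Varieties are complex and irreducible, and $0\in\N$. A {\em valuation} on a normal $\Q$-Gorenstein variety $X$ means a positive rational multiple $v$ of $\ord_E$, for a prime divisor $E$ over $X$. We write $A(v)$ for its log discrepancy and $c(v)\subset X$ for its closed centre. For multiplier ideals $\J$, Nadel vanishing and volumes, see \cite{laz}.

\begin{thm}[Summation formula \cite{takagi,jm}]\label{thm:sum}
For nonzero ideals $\mathfrak a_1,\ldots,\mathfrak a_p$ on a smooth variety,
$$\J\big((\mathfrak a_1+\cdots+\mathfrak a_p)^t\big)=\sum_{t_1+\cdots+t_p=t,\ t_j\ge 0}\J(\mathfrak a_1^{t_1}\cdots\mathfrak a_p^{t_p}).$$
\end{thm}

For an algebraic family of ideals $\mathfrak a_b$ on a smooth variety, the function $(x,b)\mapsto\lct_x(\mathfrak a_b)$ is lower semicontinuous in the Zariski topology \cite{dk}, \cite[\S 9.5.D]{laz}. Log canonical thresholds take finitely many values in an algebraic family, since the base can be stratified so that there are simultaneous log resolutions.

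We need the following form of Kawamata's subadjunction \cite{kawamata}. It is \cite[thm 1.1]{fh}, and (b) is immediate from the definition of the discriminant given there.

\begin{thm}[Fujino-Hashizume]\label{thm:adj}
Let $X$ be a normal $\Q$-Gorenstein projective variety, and let $D$ be an effective $\Q$-Cartier divisor. Let $\pi:Y\to X$ be a resolution, and write $K_Y+D_Y=\pi^*(K_X+D)$. Let $E\subset Y$ be a smooth prime divisor with coefficient $1$ in $D_Y$, and suppose that $(X,D)$ is log canonical at the generic point of $Z=\pi(E)$. Put $\Delta_E=(D_Y-E)|_E$. Then on every sufficiently high smooth projective model $Z'$ of $Z$,
$$(K_X+D)|_{Z'}\equiv K_{Z'}+B+J,$$
where $J$ is nef and $B$ has the following properties.
\begin{enumerate}
\item[(a)] Its image on the normalization of $Z$ is effective.
\item[(b)] If $P\subset Z'$ is a prime divisor and $v$ is a valuation on $E$ restricting to $\ord_P$, then the coefficient of $P$ in $B$ is at least $1-A_{(E,\Delta_E)}(v)$.
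\end{enumerate}
\end{thm}

Let $Z$ be smooth and projective, with $\Gamma=\pi_1(Z)$, and let $N$ be a line bundle on $Z$. An {\em $L^2$ section} of $N$ means a holomorphic section of its pullback to $\tilde Z$ which is square integrable for metrics pulled back from $Z$. By the mean value inequality, such a section is bounded and tends to $0$ at infinity. These sections form a Hilbert $\Gamma$-module. Its von Neumann dimension \cite{luck} is finite, and we denote it by $\htwo(N)$. Atiyah's index theorem \cite{atiyah} and the $L^2$ Kawamata-Viehweg vanishing theorem \cite{cd,eyss} give:

\begin{thm}\label{thm:index}
If $N$ is nef and big, then $\htwo(K_Z+N)=\chi(Z,K_Z+N)=h^0(Z,K_Z+N)$.
\end{thm}

\section{Volumes}

In this section, $Z$ is a smooth projective variety of dimension $k\ge1$ with generically large fundamental group $\Gamma$. Given a finite symmetric set $\Phi\subset\Gamma-\{1\}$, we call $\Sigma\subset\Gamma$ {\em $\Phi$-separated} if $\Sigma^{-1}\Sigma\cap\Phi=\emptyset$.

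\begin{lemma}\label{lemma:interp}
Let $N$ be a big line bundle, $z\in\tilde Z$ a very general point, and $s\in\N$. There is a $\Phi$ with the following property. For any $\Phi$-separated $\Sigma$ containing $1$, there is an $L^2$ section of $K_Z+N$ with any prescribed $s$-jet at $z$, and with zero $s$-jet at $\sigma z$ for all $\sigma\in\Sigma-\{1\}$.
\end{lemma}

\begin{proof}
Give $N$ a singular metric $h$ which is smooth near the image of $z$, and whose curvature dominates a K\"ahler form $\theta$. By H\"ormander's estimates, there is a line bundle, with a smooth metric of curvature $\Theta>0$, whose $L^2$ sections have no common zero. For an orthonormal basis $e_j$ of these sections, $\sum|e_j|^2$ is $\Gamma$-invariant, so it is bounded below by a positive constant. The sections vanishing to order at least $p$ at $z$ form a subspace of finite codimension. Since any finite sum of terms $|e_j|^2$ tends to $0$ at infinity, the base locus of this subspace is compact. Therefore $z$ is an isolated point of it.

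Choose sections $f_1,\ldots,f_q$ in this subspace whose only common zero in a small closed ball $U$ about $z$ is $z$. The function $\psi=\log\sum|f_j|^2$ tends to $-\infty$ at infinity. Choose $C$ with $\psi+C>0$ on $\partial U$, and put
$$\varphi=\frac{k+s}{p}(\psi+C)\ \text{ on }U,\qquad \varphi=\frac{k+s}{p}\max(\psi+C,0)\ \text{ off }U.$$
Then $\varphi$ has compact support, it is locally bounded away from $z$, and $\J(\varphi)\subseteq\mathfrak m_z^{s+1}$. Also $dd^c\varphi\ge-\frac{k+s}{p}\Theta\ge-\theta/2$ if $p$ is large. Let $\Phi$ consist of the $\gamma\ne1$ for which the support of $\varphi$ meets its translate by $\gamma$.

If $\Sigma$ is $\Phi$-separated, then $\varphi_\Sigma=\sum_{\sigma\in\Sigma}\varphi\circ\sigma^{-1}$ is bounded above, and $he^{-\varphi_\Sigma}$ has curvature at least $\theta/2$. Let $f$ be a local section with the given jet, and let $\chi$ be a cutoff function equal to $1$ near $z$. We can solve $\bar\partial g=\bar\partial(\chi f)$ with $g$ square integrable for $he^{-\varphi_\Sigma}$. (Apply \cite[chap.~5]{demailly} on the preimage of an affine open set, which is Stein, and extend.) Then $\chi f-g$ is the required section.
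\end{proof}

\begin{lemma}\label{lemma:moving}
If $\htwo(N)>0$, there is a smooth projective modification $\mu:Z'\to Z$ with $\mu^*N=P+F$, where $F$ is effective, $P$ is a nef line bundle, and $\htwo(P)\ge\htwo(N)$. If the $L^2$ sections of $N$ generate $1$-jets at some point, then $P$ is big.
\end{lemma}

\begin{proof}
The base ideal of the $L^2$ sections is coherent and $\Gamma$-invariant, so it comes from an ideal on $Z$. Let $\mu$ be a principalization, with divisor $F$. Division by the equation of $F$ is locally a bounded operation. By cocompactness, it embeds the $L^2$ sections of $N$ equivariantly into those of $P$, and the image generates $P$. An orthonormal basis therefore defines a smooth invariant metric on $P$ of semipositive curvature. The curvature is positive at any point where $1$-jets are generated.
\end{proof}

The next result is an analogue of the Clifford-Severi inequality for varieties of maximal Albanese dimension \cite{pardini,barja}.

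\begin{thm}\label{thm:severi}
For any line bundle $N$ on $Z$, we have $\vol(N)\ge k!\,\htwo(N)$.
\end{thm}

\begin{proof}
Fix an ample line bundle $G_0$ such that $G=K_Z+G_0$ is effective. For any $N'$ with $\htwo(N')>0$, lemma \ref{lemma:moving} and theorem \ref{thm:index} give
$$\htwo(N')\le\htwo(K_{Z'}+P+\mu^*G_0)=h^0(K_{Z'}+P+\mu^*G_0)\le h^0(Z,N'+G).$$
So it is enough to prove, for every $r\ge1$, that
\begin{equation}\label{eq:frob}
r^k\,\htwo(N)\le\htwo(rN+G).
\end{equation}

Apply lemma \ref{lemma:interp} to $G_0$ with $s=kr$. Give $\Omega=[0,1]^\Gamma$ the product measure, and for $\xi\in\Omega$ let
$$\Sigma=\{\gamma\mid \xi_\gamma<\xi_{\gamma\phi}\text{ for all }\phi\in\Phi\}.$$
This random set is equivariant, $\Phi$-separated, and almost surely nonempty. Fix coordinates and frames at $z$, and transport them by $\Gamma$. Order $\N^k$ by degree and then lexicographically. Write $\nu_\sigma(f)$ for the least exponent in the Taylor series of $f$ at $\sigma z$.

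For a line bundle $N'$ and $\alpha\in\N^k$, let $\HH_\alpha(N')$ be the space of $L^2$ sections with $\nu_\sigma\ge\alpha$ for all $\sigma\in\Sigma$. Taking Taylor coefficients of exponent $\alpha$ gives a bounded map
$$T_\alpha^{N'}:\HH_\alpha(N')\to\ell^2(\Sigma)\subseteq\ell^2(\Gamma),$$
whose kernel is the next space in the filtration. As $\xi$ varies, these are maps of Hilbert modules over $L^\infty(\Omega)\rtimes\Gamma$. The intersection of the $\HH_\alpha(N')$ is zero. Additivity and continuity of dimension give
$$\htwo(N')=\sum_\alpha\dim\overline{\im T^{N'}_\alpha}.$$
Each term is the expected squared length of the projection of $\delta_1\in\ell^2(\Gamma)$ to $\overline{\im T_\alpha^{N'}}$.

Let $\Omega_\alpha$ be the event that $1\in\Sigma$ and that some $f\in\HH_\alpha(N)$ has $\nu_1(f)=\alpha$. Outside $\Omega_\alpha$, the vector $\delta_1$ is orthogonal to $\im T^N_\alpha$. Hence $\htwo(N)\le\sum_\alpha\operatorname{Prob}(\Omega_\alpha)$. Now suppose that $\Omega_\alpha$ occurs, and let $\beta\in\{0,\ldots,r-1\}^k$. Choose an $L^2$ section $g$ of $G$ with $\nu_1(g)=\beta$, and with zero $s$-jet at the other points of $\Sigma z$. Then $f^rg\in\HH_{r\alpha+\beta}(rN+G)$, and its image in $\ell^2(\Sigma)$ is a nonzero multiple of $\delta_1$. Therefore
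$$\dim\overline{\im T^{rN+G}_{r\alpha+\beta}}\ge\operatorname{Prob}(\Omega_\alpha).$$
The exponents $r\alpha+\beta$ are distinct, so summing proves \eqref{eq:frob}.
\end{proof}

\begin{cor}\label{cor:vol}
Let $P$ be a nef and big line bundle on $Z$, and let $M$ be a nef $\Q$-divisor. Then
$$(K_Z+P)\cdot M^{k-1}\ge (k!)^{1/k}(M^k)^{(k-1)/k}.$$
\end{cor}

\begin{proof}
The number $\htwo(K_Z+P)$ is positive by lemma \ref{lemma:interp}, and it is an integer by theorem \ref{thm:index}. This is the nonvanishing argument of \cite{kollar,takayama}. Thus $\vol(K_Z+P)\ge k!$. The corollary follows from the Khovanskii-Teissier inequality and Fujita approximation.
\end{proof}

\begin{cor}\label{cor:P}
Suppose that $Z$ is of general type, with canonical model $Z_c$ \cite{bchm}. There is a resolution $\mu:Z'\to Z_c$ and a nef and big line bundle $P$ on $Z'$ such that $2\mu^*K_{Z_c}-P$ is $\Q$-linearly equivalent to an effective divisor.
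\end{cor}

\begin{proof}
By lemmas \ref{lemma:interp} and \ref{lemma:moving}, we have $2K_{Z'}=P+F$ on some smooth model dominating $Z_c$, with $P$ nef and big and $F$ effective. Then $F-2K_{Z'/Z_c}\sim_\Q2\mu^*K_{Z_c}-P$ is effective by the negativity lemma.
\end{proof}

Note that if $X$ has large fundamental group, these corollaries apply to a resolution of any positive dimensional subvariety of $X$ (of general type, for the second). If the group is generically large, the same holds for subvarieties through a very general point.

\section{Chains of centres}

In this section and the next, the fundamental group plays no role. Let $X$ be a normal $\Q$-Gorenstein projective $n$-fold with an ample $\Q$-divisor $M$. Embed $X$ by a very ample integer multiple $H=aM$. Write $R(Z)=\bigoplus R_j(Z)$ for the homogeneous coordinate ring of a subvariety $Z$, and $I_Z$ for its ideal sheaf.

For each $Z$ of positive dimension, fix an integer $r=r(Z)\ge1$. Fix also a subspace $W(Z)\subseteq R_r(X)$, spanned by monomials, which maps isomorphically to $R_r(Z)$. We call $W=W(Z)$ a {\em system}. A basis $f_1,\ldots,f_N$ of $W$ gives a {\em basis divisor}
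$$\frac1{arN}\sum_j\dv(f_j)\sim_\Q M.$$
Let $S_W(v)$ be the largest value of a valuation $v$ on a basis divisor. It is attained by any basis adapted to the filtration defined by $v$. Any two filtrations have a common adapted basis \cite[lemma 3.1]{az}.

A {\em mixture} is a formal sum $\W=\sum c_iW_i$ of systems with $c_i\in\Q_{>0}$. Its {\em members} are the divisors $\sum c_iD_i$, where $D_i$ is a basis divisor of $W_i$. Put $S_\W=\sum c_iS_{W_i}$. For any two valuations, some member attains $S_\W$ at both. Let $x$ be a smooth point of $X$. We say that $\W$ is {\em log canonical at $x$} if $S_\W(v)\le A(v)$ whenever $x\in c(v)$. In this case, a {\em place} at $x$ is such a $v$ for which equality holds.

The next lemma is a finite version of an inequality of Xu and Zhuang \cite{xz}, with the same proof.

\begin{lemma}\label{lemma:super}
Let $v,w$ be valuations whose centres contain $x$, and let $f_1,\ldots,f_p\in\OO_{X,x}$ be nonzero. There is a valuation $u$ with $x\in c(u)$ such that
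$$A(u)\le A(v)+A(w),\qquad u(f_j)\ge v(f_j)+w(f_j)\quad\text{for all }j.$$
\end{lemma}

\begin{proof}
We can assume that $p\ge1$ and that all $v(f_j)+w(f_j)$ are positive. Choose $T>0$ so that the numbers $e_j=T/(v(f_j)+w(f_j))$ are integers. Put $\mathfrak c=(f_1^{e_1},\ldots,f_p^{e_p})$ and $t=(A(v)+A(w))/T$. If $D=\sum t_je_j\dv(f_j)$ with $\sum t_j=t$, then $v(D)+w(D)=A(v)+A(w)$. So $v(D)\ge A(v)$ or $w(D)\ge A(w)$, and in either case $\J(D)\subseteq\mathfrak m_x$. By theorem \ref{thm:sum}, $\J(\mathfrak c^t)\subseteq\mathfrak m_x$. Hence there is a $u$ with $x\in c(u)$ and $A(u)\le t\,u(\mathfrak c)$. Scale it so that $u(\mathfrak c)=T$.
\end{proof}

Given finitely many systems $W$ and nonzero ideals $I$, we can apply the lemma to bases adapted to both $v$ and $w$, together with generators of the ideals. This gives
\begin{equation}\label{eq:super}
A(u)\le A(v)+A(w),\quad S_W(u)\ge S_W(v)+S_W(w),\quad u(I)\ge v(I)+w(I).
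\end{equation}
If $v$ and $w$ are places of $\sum c_iW_i$ at $x$, then $u$ is also a place, and $S_{W_i}(u)=S_{W_i}(v)+S_{W_i}(w)$ for every $i$.

Part (b) of the next lemma should be compared with \cite{zhuang}. Flag varieties are used as in (a) in \cite{oai}.

\begin{lemma}\label{lemma:centre}
Let $\W$ be log canonical at $x$.
\begin{enumerate}
\item[(a)] It is log canonical on a Zariski neighbourhood of $x$.
\item[(b)] Among $X$ and the centres of the places at $x$, there is a smallest one $Z$. We call it the minimal centre.
\item[(c)] Suppose that $\dim Z>0$, and let $W=W(Z)$. There is a largest $c$ such that $\W+cW$ is log canonical at $x$, and $c\in\Q_{>0}$. The minimal centre of $\W+c'W$ is $Z$ for $0<c'<c$, and it is a proper subvariety of $Z$ for $c'=c$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a complete flag in a system $W$, take the product of the base ideals of its terms. The maximum of $v$ on these ideals is $arN\,S_W(v)$. So log canonicity of $\W$ is tested by a family of ideals parametrized by a product of flag varieties. This parameter space is projective, so (a) follows from semicontinuity. For (b), apply \eqref{eq:super} to two places and the ideals of their centres. This gives a place whose centre lies in both.

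In (c), $c$ is the minimum of $\lct_x(X,D;D')$ over members $D$ of $\W$ and basis divisors $D'$ of $W$. Only finitely many values occur, and some are finite because an element of $W$ vanishes at $x$. They are positive because every log canonical centre of $(X,D)$ through $x$ contains $Z$, while $D'$ does not. If $c'<c$, a place of $\W+c'W$ must have $S_W=0$, so it is a place of $\W$. A place of $\W$ has $S_W=0$, so it remains a place for all $c'\le c$. Finally $\W+cW$ has a place with $S_W>0$. Its centre does not contain $Z$, which proves the last statement.
\end{proof}

Starting from the empty mixture, we obtain the {\em chain} at $x$:
$$X=Z_0\supsetneq Z_1\supsetneq\cdots\supsetneq Z_{\ell+1}=\{x\},\qquad \W_t=\sum_{i<t}c_iW_i,\quad W_i=W(Z_i).$$
Here $\W_t$ is log canonical at $x$ with minimal centre $Z_t$. Put $\lambda(x)=c_0+\cdots+c_\ell$.

\begin{prop}\label{prop:sep}
Let $x\ne y$ be smooth points, and let $\lambda>\max(\lambda(x),\lambda(y))$.
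\begin{enumerate}
\item[(a)] There is an effective $D\sim_\Q\lambda'M$, with $\lambda'<\lambda$, whose non-klt locus has $x$ as an isolated point.
\item[(b)] After possibly exchanging $x$ and $y$, we can also arrange that this locus contains $y$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $t$ be the first index at which the pairs $(c_t,Z_{t+1})$ for the two points differ. We can assume that $c_t(y)\le c_t(x)$. The mixture $\W_t+c_t(y)W_t$ is log canonical at both points. Let $Z_x$ and $Z_y$ be its minimal centres. If $x\in Z_y$ then $Z_x\subseteq Z_y$, and symmetrically. When $c_t(y)<c_t(x)$, we have $Z_x=Z_t\supsetneq Z_y$, so $x\notin Z_y$. When $c_t(y)=c_t(x)$, we have $Z_x\neq Z_y$, so again $x\notin Z_y$ after a possible exchange.

Let $w$ be a place with centre $Z_y$. Let $v$ be a place of the last mixture in the chain at $x$, with centre $x$. Choose a member $D_0$ of that mixture adapted to both. Then $(X,D_0)$ is log canonical at $x$, $v(D_0)=A(v)$ and $w(D_0)\ge A(w)$. Let $\mathfrak a$ be the product of the ideal sheaves $\{v\ge A(v)\}$ and $\{w\ge A(w)\}$. Let $D_1$ be a general divisor in $|\mathfrak a\otimes\OO(jH)|$, with $j$ large. This linear system is free on a punctured neighbourhood of $x$. By Bertini's theorem, $D=(1-\eta)D_0+\eta D_1$ proves (b) for small rational $\eta>0$. For (a), omit $w$.
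\end{proof}

We will need a place which does not see how sections were lifted from $Z_i$ to $X$.

\begin{lemma}\label{lemma:place}
For $1\le t\le\ell$, there is a place $w$ of $\W_t$ with centre $Z_t$ such that
$$w(I_{Z_i})>w(f)\qquad\text{for all }1\le i\le t\text{ and }0\ne f\in W_i.$$
\end{lemma}

\begin{proof}
Let $w_i$ be a place of $\W_i$ with centre $Z_i$. Then $S_{W_j}(w_i)=0$ for $j\ge i$, so $w_i$ is a place of $\W_{t+1}$ for $i\le t$. Put $C_j=a\,r(Z_j)\dim W_j$, so that $w(f)\le C_jS_{W_j}(w)$ for all $w$ and $0\neq f\in W_j$. By descending induction on $i$, we find a place $w$ of $\W_t$ with centre $Z_t$ such that
$$w(I_{Z_j})>C_jS_{W_j}(w)\qquad(i\le j\le t).$$
For $i=t$, take $w_t$. Given $w$ for some $i>1$, apply \eqref{eq:super} to the places $w$ and $Tw_{i-1}$ of $\W_{t+1}$. The resulting $u$ has $S_{W_j}(u)=S_{W_j}(w)$ for $j\ge i-1$. So the old inequalities persist, and the one for $j=i-1$ holds when $T$ is large. Since $S_{W_t}(u)=0$, it is a place of $\W_t$. Its centre lies in $Z_t$, hence equals $Z_t$.
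\end{proof}

\section{Estimates along a chain}

For the chain at $x$, put
$$k_i=\dim Z_i,\quad u_i=(M^{k_i}\cdot Z_i)^{1/k_i},\quad\lambda_t=\sum_{i<t}c_i,\quad\omega_t=\sum_{i\le t}\frac{c_i}{k_i+1},$$
with $\omega_{-1}=0$. Fix $0<\epsilon<1$. We take each $r(Z)$ to be large, in a way that depends on $Z$ and $\epsilon$ but not on the rest of the chain.

\begin{lemma}\label{lemma:lattice}
Let $q_1,\ldots,q_k>0$. The mean of $\sum q_j\alpha_j$ over $N$ distinct points $\alpha\in\N^k$ is at least
$$\frac k{k+1}(k!\,N\,q_1\cdots q_k)^{1/k}-\frac12\sum q_j.$$
\end{lemma}

\begin{proof}
Replace each $\alpha$ by $\alpha+[0,1]^k$. This adds $\frac12\sum q_j$ to the mean. Among subsets of the orthant of volume $N$, the mean is least on a simplex $\sum q_j\alpha_j\le T$.
\end{proof}

\begin{lemma}\label{lemma:module}
Let $Y\subseteq X$ be a subvariety of dimension $d$. The following holds for all sufficiently large $r$. Let $Q$ be an embedded projective variety of dimension $k$, with $1\le k\le d$, and let $\delta\le\min(\deg Q,(an)^n)$ be a positive integer. Let $p\in Q$ be a smooth point, and trivialize $\OO(1)$ near $p$. Suppose that $V_0,\ldots,V_r$ are subspaces of a free $\OO_{Q,p}$-module of finite rank, with
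$$\dim V_j=\dim R_j(Y),\qquad R_1(Q)\,V_j\subseteq V_{j+1}.$$
Then $V_r$ has a basis whose mean order of vanishing at $p$ is at least $(1-\epsilon)k\delta^{1/k}r/(d+1)$.
\end{lemma}

\begin{proof}
Choose local coordinates $z$ and a basis $e_\beta$ of the module. Order the terms $z^\alpha e_\beta$ by $|\alpha|$, then lexicographically in $\alpha$, then by $\beta$. Let $\Gamma_j(\beta)$ be the set of $\alpha$ for which $z^\alpha e_\beta$ is the least term of an element of $V_j$. Thus $\sum_\beta|\Gamma_j(\beta)|=N_j:=\dim R_j(Y)$. Let $\Lambda_j\subset\N^k$ be the corresponding set for $R_j(Q)$. We have $\Gamma_j(\beta)+\Lambda_i\subseteq\Gamma_{j+i}(\beta)$. Since $\Lambda_1$ contains $0$ and the unit vectors, $\Lambda_k\supseteq\{0,1\}^k$. Projecting $Q$ birationally to a hypersurface shows that
$$|\Lambda_i|\ge\delta(i-\delta)^k/k!\qquad(i\ge\delta).$$
Fix $i$ with $(i-(an)^n)/(i+n)>1-\epsilon/2$, and put $g=|\Lambda_i|^{1/k}$.

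The Brunn-Minkowski inequality, applied to unions of unit cubes, gives
$$|\Gamma_{j+i+k}(\beta)|^{1/k}\ge|\Gamma_j(\beta)+\Lambda_i+\{0,1\}^k|^{1/k}\ge|\Gamma_j(\beta)|^{1/k}+g$$
when $\Gamma_j(\beta)$ is nonempty. So $\Psi_j=\sum_\beta|\Gamma_j(\beta)|^{1+1/k}$ satisfies $\Psi_{j+i+k}\ge\Psi_j+(k+1)gN_j$. Since $N_j$ is eventually a polynomial of degree $d$, summing gives
$$\Psi_r\ge(1-o(1))\frac{(k+1)g}{i+k}\cdot\frac{rN_r}{d+1},$$
where the $o(1)$ depends only on $Y$, $i$ and $k$. Take a basis of $V_r$ with distinct least terms. By lemma \ref{lemma:lattice}, the sum of its orders is at least $\frac k{k+1}(k!)^{1/k}\Psi_r-\frac k2N_r$. The lemma follows.
\end{proof}

In the next proposition, the centres may be singular at $x$. As in \cite{as}, we work at a nearby general point. Subadjunction alone would give (b) without the term $k\omega_{t-1}$, but this term is essential for us.

\begin{prop}\label{prop:general}
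Let $0\le t\le\ell$, $Z=Z_t$ and $k=k_t$. Let $\hat Z$ be a resolution of $Z$. Then
\begin{enumerate}
\item[(a)] $(1-\epsilon)\,\omega_t\min(u_t,n)\le1$,
\item[(b)] $K_{\hat Z}\cdot M^{k-1}\le K_X\cdot M^{k-1}\cdot Z+\big(\lambda_t-(1-\epsilon)k\,\omega_{t-1}\big)u_t^k$.
\end{enumerate}
\end{prop}

\begin{proof}
When $t=0$, (b) is an equality. Also (a) follows from lemma \ref{lemma:module} with $V_j=R_j(X)$, because a log canonical divisor has multiplicity at most $n$. So let $t\ge1$.

The place in lemma \ref{lemma:place} is a multiple of $\ord_E$, for a smooth divisor $E$ on a resolution $Y$ of $X$. Let $g:E\to Z$ be the projection, and let $\G_b=g_*\OO_E(-bE)$, which is torsion free. An element $f\in R_j(X)$ with $\ord_Ef=b$ has a leading form in $H^0(Z,\G_b(j))$.

Fix $i\le t$, and put $r=r(Z_i)$. Let $b_i=\ord_E(I_{Z_i})$ if $i\geq 1$, and let $b_0$ exceed the orders of all nonzero elements of $W_0$. For $j\le r$, let $V_j$ be the span of the leading forms of the elements of $R_j(X)$ of order less than $b_i$. This is a graded space of sections of $\G(j)$, where $\G=\bigoplus_{b<b_i}\G_b$. Clearly $R_1(Z)V_j\subseteq V_{j+1}$.

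We claim that $f\in R_j(X)$ has order at least $b_i$ if and only if it vanishes on $Z_i$. One direction is clear. If $f$ does not vanish on $Z_i$, multiply it by the $(r-j)$th power of a linear form not vanishing on $Z$. The product has the same order, and it is congruent modulo $I_{Z_i}$ to a nonzero element of $W_i$. By lemma \ref{lemma:place}, its order is less than $b_i$. This proves the claim. Therefore $\dim V_j=\dim R_j(Z_i)$, and every homogeneous basis of $V_r$ consists of the leading forms of a basis of $W_i$ adapted to $\ord_E$.

Let $p$ be a general point of $Z$. Then $X$, $Z$ and $g$ are smooth over $p$, and the sheaves $\G$ are free at $p$. By lemma \ref{lemma:centre}, $\W_{t+1}$ is log canonical at $p$. A component $F$ of $g^{-1}(p)$ has codimension $k$ in $E$, and it lies on no exceptional divisor other than $E$. Apply lemma \ref{lemma:module} with $Q=Z$ and $\delta=(a\min(u_t,n))^k$. The basis can be taken homogeneous, since $V_r$ is graded. Doing this for each $i\le t$ gives a member $D$ of $\W_{t+1}$ for which $E$ is a log canonical place. Near a general point of $F$, the divisor $\Delta_E$ of theorem \ref{thm:adj} is the corresponding weighted sum of the divisors of the leading forms. Hence
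$$\mult_F\Delta_E\ge\sum_{i\le t}\frac{c_i}{a}\cdot\frac{(1-\epsilon)k\delta^{1/k}}{k_i+1}=(1-\epsilon)k\,\omega_t\min(u_t,n).$$
By adjunction, $(E,\Delta_E)$ is log canonical there, so the left side is at most $k$. This proves (a).

For (b), choose a finite linear projection $\phi:Z\to\PP^k$ and a general point $o\in\PP^k$. Its fibre consists of general points $p_1,\ldots,p_d$, where $d=(au_t)^k$. Regard the $V_j$ as spaces of sections of $(\phi_*\G)(j)$, and apply lemma \ref{lemma:module} with $Q=\PP^k$ and $\delta=1$. The order at $o$ is the least of the orders at the $p_j$. So we get a member $D$ of $\W_t$, with log canonical place $E$, such that $\Delta_E$ has multiplicity at least
$$\gamma=(1-\epsilon)k\,\omega_{t-1}/a$$
along a component $F_j$ of $g^{-1}(p_j)$ for every $j$.

Let $Z^+$ be the blow up of the normalization of $Z$ at the $p_j$, with exceptional divisors $P_j$. (If $k=1$, then $P_j=p_j$.) Apply theorem \ref{thm:adj} on a model $Z'$ dominating $Z^+$. The valuation $\mult_{F_j}$ restricts to $\ord_{P_j}$, and its log discrepancy for $(E,\Delta_E)$ is at most $k-\gamma$. So $P_j$ has coefficient at least $1-k+\gamma$ in $B$. Projection from $o$ gives a morphism $Z^+\to\PP^{k-1}$. A general fibre $C$ avoids any given subset of codimension two, so it lifts to $Z'$ and meets no divisor exceptional over $Z^+$. It meets each $P_j$ once. Therefore
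$$K_{Z'}\cdot C=K_{\hat Z}\cdot H^{k-1}+(k-1)d,\qquad B\cdot C\ge(1-k+\gamma)d,\qquad J\cdot C\ge0.$$
Adding these gives
$$(K_X+\lambda_tM)\cdot H^{k-1}\cdot Z\ge K_{\hat Z}\cdot H^{k-1}+\gamma d.$$
Dividing by $a^{k-1}$ proves (b).
\end{proof}

When the centres are smooth, there is a further inequality. For equal weights it is essentially Helmke's \cite{helmke}. The new feature is that the weights can be chosen after the chain is known.

\begin{prop}\label{prop:weights}
Let $0\le t\le\ell$, and suppose that $Z_0,\ldots,Z_t$ are smooth at $x$. For any $q_1,\ldots,q_n\in[1/n,3]$,
$$(1-\epsilon)\sum_{i\le t}c_iu_i\frac{k_i}{k_i+1}(q_1\cdots q_{k_i})^{1/k_i}\le q_1+\cdots+q_n.$$
\end{prop}

\begin{proof}
We can assume that the $q_j$ are rational. Choose parameters $z_j$ at $x$ such that each $Z_i$ is defined by the $z_j$ with $j>k_i$. Let $v$ be the monomial valuation with weights $q_j$, so that $A(v)=\sum q_j$. Let $v_i$ be the monomial valuation on $Z_i$ with weights $q_1,\ldots,q_{k_i}$. It defines a filtration of $W_i$. Let $s_i$ be the mean of $v_i$ on an adapted basis, divided by $a\,r(Z_i)$. Since $r(Z_i)$ is large, lemma \ref{lemma:lattice} gives
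$$s_i\ge(1-\epsilon)u_i\frac{k_i}{k_i+1}(q_1\cdots q_{k_i})^{1/k_i}.$$
We must show that $\sum_{i\le t} c_is_i\le A(v)$. This is clear if $t=0$. Otherwise take $w$ from lemma \ref{lemma:place}, and a basis of each $W_i$ adapted to both $w$ and $v_i$. Near $x$, write each basis element as $f=f'+f''$, with $v(f')=v_i(f)$ and $f''\in I_{Z_i}$. Then $w(f'')>w(f)=w(f')$. Apply lemma \ref{lemma:super} to $v$, $Tw$ and all the nonzero $f',f''$. When $T$ is large, we get $u(f)\ge v_i(f)+Tw(f)$ for every basis element. Since $\W_{t+1}$ is log canonical at $x$,
$$\sum_{i\le t}c_is_i+TA(w)\le S_{\W_{t+1}}(u)\le A(u)\le A(v)+TA(w).\qedhere$$
\end{proof}

\section{The main theorems}

We now take $\epsilon$ sufficiently small in terms of $n$. For $0<\tau\le n$, put
$$\omega(\tau)=\omega_t\quad\text{if }k_{t+1}<\tau\le k_t,\qquad\nu(\tau)=\int_\tau^n\omega.$$
Since $c_i=(k_i+1)(\omega_i-\omega_{i-1})$, summation by parts gives $\lambda_t=\nu(k_t)+(k_t+1)\omega_{t-1}$. Therefore
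\begin{equation}\label{eq:parts}
\lambda(x)=\nu(0)+\omega_\ell,\qquad\lambda_t-(1-\epsilon)k_t\omega_{t-1}\le\nu(k_t)+(1+\epsilon n)\omega_{t-1}.
\end{equation}

\begin{proof}[Proof of theorem \ref{thm:free}]
Take $M=L$, and consider the chain at any point $x$. Since $u_t\ge1$, proposition \ref{prop:general}(a) gives $\omega_t\le1/(1-\epsilon)$. Put $\rho=\nu+4$, and let $k=k_t$. By corollary \ref{cor:vol}, proposition \ref{prop:general}(b), \eqref{eq:parts} and the nefness of $L-K_X$,
$$(k!)^{1/k}u_t^{k-1}\le(K_{\hat Z_t}+L)\cdot L^{k-1}\le\big(2+\nu(k)+(1+\epsilon n)\omega_{t-1}\big)u_t^k\le\rho(k)u_t^k.$$
Hence $\min(u_t,n)\ge k/(e\rho(k))$. Using proposition \ref{prop:general}(a) again, we get $\omega_t\le3\rho(k_t)/k_t$. Since $\rho$ is decreasing, it follows that
$$-\rho'(\tau)=\omega(\tau)\le3\rho(\tau)/\tau$$
away from the $k_t$. Therefore $\rho(\tau)\le4(n/\tau)^3$.

If $n\ge16$, then $\kappa=2n^{3/4}\le n$, and
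$$\lambda(x)\le\nu(\kappa)+\frac{\kappa+1}{1-\epsilon}\le\frac12n^{3/4}-4+\frac{2n^{3/4}+1}{1-\epsilon}<\frac52n^{3/4}.$$
If $n<16$, then $\lambda(x)\le(n+1)/(1-\epsilon)<\frac52n^{3/4}$. So $\lambda(x)<m$ for all $x$.

Let $D$ be a divisor given by proposition \ref{prop:sep}. By Nadel vanishing, sections of $K_X+mL$ extend from the zero scheme of $\J(D)$. Part (a) gives a section which is nonzero at any given point. Given two points, part (b) gives a section vanishing at exactly one of them.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:bir}]
We apply sections 3 and 4 to the canonical model $X_c$, with $M=K_{X_c}$. Let $\mu:X'\to X_c$ and $P$ be as in corollary \ref{cor:P}. Choose a countable algebraically closed field $F_0\subset\C$ over which these data and the embedding of $X_c$ are defined. Call a point {\em generic} if it lies on no proper subvariety defined over $F_0$. After enlarging $F_0$, we can assume the following for every positive dimensional subvariety $Z$ through a generic point, and every resolution $\hat Z$ of $Z$ mapping to $X'$: the fundamental group of $\hat Z$ is generically large, $P|_{\hat Z}$ is big, and $(2M-P)|_{\hat Z}$ is $\Q$-linearly equivalent to an effective divisor. If $\dim Z=k$, it follows that
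\begin{equation}\label{eq:PM}
2^kM^k\cdot Z\ge P^k\cdot\hat Z\ge1,\qquad P\cdot M^{k-1}\cdot\hat Z\le2M^k\cdot Z.
\end{equation}

Consider the chain at a generic point $x$. We claim that each $Z_t$ is smooth at $x$. Choose a smooth point $x'$ of $Z_t$ which is generic in $X_c$, and an automorphism $\sigma$ of $\C$ over $F_0$ with $\sigma x=x'$. The systems are spanned by monomials, so $\sigma$ preserves $\W_t$. Thus $\W_t$ is log canonical at $x'$, with minimal centre $\sigma Z_t$. But $Z_t$ is also the centre of a place at $x'$ (or all of $X_c$), so $\sigma Z_t\subseteq Z_t$. These varieties have the same dimension, hence they are equal. This proves the claim.

By \eqref{eq:PM} and proposition \ref{prop:general}(a), $\omega_t\le2/(1-\epsilon)$. Put $\rho=\nu+6$. As before, corollary \ref{cor:vol}, proposition \ref{prop:general}(b), \eqref{eq:parts} and \eqref{eq:PM} give, for $k=k_t$,
\begin{equation}\label{eq:u}
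(k!)^{1/k}u_t^{k-1}\le(K_{\hat Z_t}+P)\cdot M^{k-1}\le\rho(k)u_t^k.
\end{equation}

Let $\kappa=\lceil3n^{2/5}\rceil$. If $\kappa>n$, then $\lambda(x)\le2(n+1)/(1-\epsilon)<16n^{2/5}-1$. Suppose that $\kappa\le n$, and let $t$ be the last index with $k_t\ge\kappa$. We use the weights
$$q_j=(e/\kappa!)^{1/\kappa}\quad(j\le\kappa),\qquad q_j=1/j\quad(j>\kappa),$$
which are nearly extremal for Carleman's inequality. Then $q_1\cdots q_k=e/k!$ for $k\ge\kappa$. Since $\kappa!\ge e(\kappa/e)^\kappa$, we have $\sum q_j\le e+\log(n/\kappa)$. Also $(1-\epsilon)\frac k{k+1}e^{1/k}\ge1$ for $1\le k\le n$, since $\epsilon$ is small. So proposition \ref{prop:weights} and \eqref{eq:u} imply
\begin{equation}\label{eq:carleman}
\sum_{i\le t}\frac{c_i}{\rho(k_i)}\le e+\log\frac n\kappa.
\end{equation}

Let $\tau$ decrease from $n$ to $\kappa$, and put
$$s=-\log(\tau+1),\qquad\theta=(\tau+1)\,\omega(\tau)/\rho(\tau).$$
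Starting from $0$, the function $\theta$ jumps up by $c_i/\rho(k_i)$ at $\tau=k_i$. Between the jumps,
$$\frac{d\log\rho}{ds}=\theta,\qquad\frac{d\theta}{ds}=-\theta-\theta^2.$$
Since the final value of $\theta$ is nonnegative, the left side of \eqref{eq:carleman} is at least $\int(\theta+\theta^2)\,ds$. The interval of integration has length at most $\log(n/\kappa)$, and $\theta+\theta^2\ge\frac73\theta-\frac49$. Therefore
$$\frac73\log\frac{\rho(\kappa)}6\le e+\frac{13}9\log\frac n\kappa,$$
which gives
$$\rho(\kappa)\le6e^{3e/7}(n/\kappa)^{13/21}\le20(n/\kappa)^{2/3}\le10\,n^{2/5}.$$
By \eqref{eq:parts},
$$\lambda(x)\le\rho(\kappa)-6+\frac{2(\kappa+1)}{1-\epsilon}<16n^{2/5}-1.$$

Thus $\lambda(x)<m-1$ at every generic point. Given two distinct generic points, take $D$ from proposition \ref{prop:sep}(b). The divisor $D'=\mu^*D+(m-1)K_{X'/X_c}$ is effective, and it agrees with $D$ near the two points. Moreover $(m-1)K_{X'}-D'$ is nef and big. By Nadel vanishing, some section of $mK_{X'}$ vanishes at exactly one of the points. The $m$-canonical map is defined over $F_0$, so it is regular at all generic points, and we have shown that it separates any two of them. If it were not birational, the fibre through a generic point would contain a second one. Therefore it is birational.
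\end{proof}

\end{document}
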